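\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Improving Dirichlet's Theorem on self-similar sets]
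{Improving Dirichlet's Theorem on self-similar sets:\\ an exact dimension formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent Let $K\subset\R$ be any self-similar set with the open set condition.
Let $E$ be the set of irrationals whose Dirichlet constant is below a given level,
or whose partial quotients eventually lie in a given finite set. We prove that
$\dim(K\cap E)=\max\{0,\dim K+\dim E-1\}$. No largeness or genericity is assumed.
For homothetic self-similar sets of $m\times n$ matrices, and sets defined by
bounded diagonal orbits in the space of lattices, we prove that codimensions add
whenever their sum is less than one. The proof rests on an equidistribution
theorem for expanding measures conditioned on an exponentially unlikely event.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dirichlet's theorem}
Fix $m,n\ge1$ and put $N=mn$. We identify the space $M_{m,n}$ of real $m\times n$
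matrices with $\R^N$, and write $\|\cdot\|$ for the sup norm. For $Y\in M_{m,n}$
and $H\ge1$ consider the system
\begin{equation}\label{dt}
\|Y\mathbf q-\mathbf p\|\le\sigma H^{-n},\qquad 0<\|\mathbf q\|\le\sigma H^{m},
\qquad \mathbf p\in\Z^m,\ \mathbf q\in\Z^n .
\end{equation}
Dirichlet's Theorem (DT) provides a solution when $\sigma=1$. The \emph{Dirichlet
constant} $\sigma(Y)$ is the infimum of those $\sigma$ for which \eqref{dt} is
solvable for all large $H$. Thus DT can be improved for $Y$ when $\sigma(Y)<1$.
Davenport and Schmidt \cite{DS} showed that such $Y$ form a null set, and that an
irrational number has this property exactly when it is badly approximable.

The first statement has been extended to many singular measures. See \cite{KW2} for
friendly measures and small $\sigma$, \cite{Sha} for curves, and Shi \cite{Shi} for
measures of local maximal dimension without loss of mass. Self-similar measures
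were treated in \cite{EFS} and \cite{SW}, and effectively in \cite{BHZ}. In the
other direction, badly approximable points have full dimension in many fractals
\cite{KW1,KTV}. These results leave open how large a part of a given fractal admits
an improvement by a \emph{given} amount. This is the question we address.

\subsection{Improvability of DT on fractals}
By a \emph{self-similar set} in $M_{m,n}$ we mean the attractor $K$ of finitely many maps
\begin{equation}\label{ifs}
f_i(Y)=\lambda_iY+b_i,\qquad 0<|\lambda_i|<1 .
\end{equation}
On the line this is the usual notion. We abbreviate the open set condition by OSC.
Dimension means Hausdorff dimension, and $\dim\emptyset=0$.

\begin{theorem}\label{tline}
Let $K\subset\R$ be a self-similar set with OSC. For $0<\sigma\le1$ let $D_\sigma$
be the set of irrational $Y$ with $\sigma(Y)<\sigma$. Then
\[
\dim(K\cap D_\sigma)=\max\{0,\ \dim K+\dim D_\sigma-1\}.
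\]
\end{theorem}

This is a special case of a dynamical statement. Let $G=SL(m+n,\R)$, let
$X=G/SL(m+n,\Z)$, and put
\[
a_t=\begin{pmatrix}2^{nt/(m+n)}I_m&0\\0&2^{-mt/(m+n)}I_n\end{pmatrix},\qquad
u(Y)=\begin{pmatrix}I_m&Y\\0&I_n\end{pmatrix}.
\]
Given a base point $x\in X$ we write $z_t(Y)=a_tu(-Y)x$. For an open set
$\cU\subset X$, let $E(\cU,x)$ be the set of $Y$ such that $(z_t(Y))_{t\ge0}$ is
bounded and has all its limit points, as $t\to\infty$, in $\cU$. For a compact
$(a_t)$-invariant set $\Omega$, let $h(\Omega)\in[0,N]$ be the topological entropy
of $a_1$ on $\Omega$. All logarithms are to base $2$. Let $h(\cU)$ be the supremum
of $h(\Omega)$ over such $\Omega\subset\cU$, or $0$ if there is none.

\begin{theorem}\label{tmain}
Let $K\subset M_{m,n}$ be self-similar, $\cU\subset X$ open and $x\in X$. Put
$\kappa=\dim K+h(\cU)-N$.
\begin{enumerate}
\item If $\kappa>N-1$, then $\dim(K\cap E(\cU,x))\ge\kappa$.
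\item If $K$ satisfies OSC, then $\dim(K\cap E(\cU,x))\le\max\{N-1,\kappa\}$.
\end{enumerate}
\end{theorem}

Applied to cubes, the theorem gives $\dim E(\cU,x)=h(\cU)$ as soon as one of the two
numbers exceeds $N-1$. Writing $\codim=N-\dim$, we deduce:

\begin{corollary}\label{ccodim}
If $K$ is self-similar with OSC and $E=E(\cU,x)$, then
\[
\min\{1,\codim(K\cap E)\}=\min\{1,\codim K+\codim E\}.
\]
In particular this holds, for all $\sigma,c>0$, when $E$ is the set of badly
approximable matrices with $\sigma(Y)<\sigma$, and when $E$ is the set of $Y$ with
$\liminf_{\mathbf q\to\infty}\|\mathbf q\|^n\min_{\mathbf p}\|Y\mathbf q-\mathbf p\|^m>c$.
\end{corollary}

\begin{remark}
For $N=1$ this determines the dimension in all cases. For $N>1$ we do not treat
rotations in \eqref{ifs}, unbounded orbits, or total codimension at least $1$.
Some such restriction on codimension is needed. For vectors, a cube in a coordinate
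hyperplane has codimension $1$ and misses the badly approximable vectors, which
have codimension $0$.
\end{remark}

The formula in Theorem \ref{tline} is the one predicted by independence. For sets
invariant under $\times2$ and $\times3$ the corresponding \emph{upper} bound is
Furstenberg's intersection conjecture, proved by Shmerkin \cite{Shm} and Wu
\cite{Wu}. Lower bounds for two sets in a prescribed position are of a different
nature. The stable intersection theorem of Moreira and Yoccoz \cite{MY} concerns
generic pairs of Cantor sets. Results on the dimension \cite{HS} or absolute
continuity \cite{ARW} of convolutions do not single out a translate. The closest
Diophantine result we know is that of He and Liao \cite{HL}, who prove an analogous
formula for well approximable numbers in a class of sufficiently thick self-similar
sets. In Theorem \ref{tline} either set may have small dimension, and equality holds
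all the way down to the critical value.

\subsection{Example: continued fractions}
For a finite nonempty set $A\subset\mathbb N$, let $F_A$ be the set of irrationals
all but finitely many of whose partial quotients lie in $A$.

\begin{theorem}\label{tcf}
For every self-similar $K\subset\R$ with OSC and every such $A$,
\[
\dim(K\cap F_A)=\max\{0,\ \dim K+\dim F_A-1\}.
\]
\end{theorem}

For instance $\dim F_{\{1,2\}}=0.53128\ldots$ by \cite{JP}. So the numbers in the
middle-third Cantor set whose partial quotients are eventually $1$ or $2$ form a set
of dimension
\[
\tfrac{\log2}{\log3}+\dim F_{\{1,2\}}-1=0.16221\ldots
\]

\subsection{Method of proof}
In Section \ref{schain} we model $E(\cU,x)$ by a Cantor set with a measure $\nu$.
Let $\mu$ be the natural measure on $K$. We sample a point from each measure,
condition on the two points being at distance about $2^{-T}$, and expand their
difference by $2^T$. Theorem \ref{tequi} says that the result is equidistributed,
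provided that there are enough such close pairs. Equidistribution at time $T$
determines the number of close pairs at time $T+1$. So the hypothesis reproduces
itself, and Section \ref{sappl} deduces both bounds from this.

Theorem \ref{tequi} is proved by a finite-time form of the exponential drift of
Benoist and Quint \cite{BQ}. As in Eskin and Mirzakhani \cite{EM}, we compare two
futures of a pair of nearby points. The difficulty is that the conditioning might
remove all pairs at the required distance. Theorem \ref{tcentre} rules this out: a
uniformly branching family of bounded orbits is spread out along the centralizer of
$a_t$ at a prescribed time, and not only on average. Its proof adapts the commutator
argument of Einsiedler and Katok \cite{EK}. The theorem of Simmons and Weiss
\cite{SW} is used once, to reach a suitable initial position.

\section{Preliminaries}

\subsection{The homogeneous space}
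We use a right invariant Riemannian metric on $G$ and the induced metric on $X$, and
put $|g|=\dist(g,e)$. We write $\ll$ and $O(\cdot)$ for bounds up to a constant. Let
$U^+=\{u(s)\}$, and let $U^-=\{\bar u(S)\}$ be the opposite block unipotent group.
Let $G^0$ be the centralizer of $(a_t)$ and $P^\pm=G^0U^\pm$. The Lie algebras are
$\g_+,\g_-,\g_0,\mathfrak p^\pm$, and we regard $s$ and $S$ as elements of $\g_+$
and $\g_-$. Then
\[
a_tu(s)a_{-t}=u(2^ts),\qquad a_t\bar u(S)a_{-t}=\bar u(2^{-t}S),\qquad
[\g_+,\g_-]=\g_0 .
\]
Put $d=\dim\g_0=m^2+n^2-1$. For
$g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ let
$g\cdot Y=(AY+B)(CY+D)^{-1}$ where this is defined, so that
$gu(Y)\in u(g\cdot Y)P^-$. An element
$w=\left(\begin{smallmatrix}A&0\\C&D\end{smallmatrix}\right)\in\mathfrak p^-$
induces the vector field
\begin{equation}\label{field}
w(s)=As-sD-sCs .
\end{equation}

\subsection{Entropy}
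For a discrete random variable $A$, the information function is
$I(A|B)=-\log\PP(A|B)$, evaluated at the sample point. Suppose that on an event $E$
the variable $A$ takes at most $2^b$ values for each value of $B$. Then for $y\ge0$
\begin{equation}\label{info}
\PP\big(E,\ I(A|B)\ge b+y\big)\le2^{-y},\qquad\text{so}\qquad
\EE\big[1_E(I(A|B)-b)_+\big]\le2 .
\end{equation}
In particular, if $A$ and $B$ determine each other up to $O(1)$ possibilities, then
$\EE|I(A)-I(B)|=O(1)$.

\subsection{Regular random matrices}
A cube of \emph{level} $t$ is a dyadic cube of side $2^{-t}$, and $D_t(Y)$ is the one
containing $Y$. All random matrices below take values in a fixed bounded set. When
$N-1<\kappa\le N$ is given, we put
\[
\Delta=\frac{\kappa-N+1}4,\qquad \theta=\frac{\Delta}{4d},\qquad
\rho=\lfloor\theta T\rfloor ,
\]
where $T$ is a large integer.

\begin{definition}\label{dreg}
A set $F\subset M_{m,n}$ is $(\kappa,\eps,T)$-\emph{thin} if, for
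$0\le t\le t+l\le T$, each cube of level $t$ contains $O(2^{(\kappa+\eps)l})$ cubes
of level $t+l$ that meet $F$. A random matrix $Y$ is
$(\kappa,\eps,T)$-\emph{regular} if it takes values in such a set and
$\PP(Y\in D)\ll2^{-(\kappa-\eps)T}$ for all cubes $D$ of level $T$. These notions are
used along sequences $T\to\infty$, with constants independent of $T$.
\end{definition}

Let $L$ be a large integer. A time $t\in[0,T-L]$ is \emph{rich} at a sample point if
\[
I(D_{t+L}(Y)|D_t(Y))\ge(N-1+3\Delta)L=(\kappa-\Delta)L,
\]
and \emph{poor} otherwise. A \emph{quadric} is the zero set of a nonconstant real
polynomial of degree at most $2$ on $\R^N$. In a bounded region, its
$2^{-L}$-neighbourhood meets $O(2^{(N-1)L})$ cubes of level $L$, uniformly in the
polynomial \cite{Wo}. A probability measure is $L$-\emph{spread} if it gives mass at
most $1-2^{-L}$ to the open $2^{-L}$-neighbourhood of every quadric. This property
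passes to weak limits.

\begin{lemma}\label{lrich}
Let $Y$ be $(\kappa,\eps,T)$-regular under $\PP$. The following hold with constants
independent of $L$.
\begin{enumerate}
\item Each residue class modulo $L$ contains at most $(2\eps T+\Xi)/(\Delta L)$ poor
times, where $\Xi\ge0$ and $\EE\,\Xi\ll T/L+L$.
\item If on an event $E$ the variable $D_{t+L}(Y)$ takes at most $b$ values for each
value of $D_t(Y)$, then $\PP(E,\ t\text{ rich})\le b2^{-(N-1+3\Delta)L}$.
\item Suppose $\PP=\PP'(\cdot|E)$. Let $A$ be a discrete variable and $s$ a bounded
random matrix. Assume that on $E$, for one choice of sign, $(A,s\pm2^tY)$ takes
$O(1)$ values for each value of $D_t(Y)$. Then
\[
\PP'\big(E,\ t\text{ rich, the $\PP'$-law of $s$ given $A$ is not $L$-spread}\big)
\ll2^{-\Delta L}.
\]
This remains true if $s$ is rounded with error at most $2^{-L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\iota_t=I(D_{t+L}(Y)|D_t(Y))$. Along a residue class the sum of the $\iota_t$
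telescopes. It is at least $(\kappa-\eps)T$, up to an error of expectation $O(L)$. By
\eqref{info}, $\EE(\iota_t-(\kappa+\eps)L)_+=O(1)$. Hence
$\sum_t((\kappa+\eps)L-\iota_t)_+\le2\eps T+\Xi$, and each poor time contributes at
least $\Delta L$. This proves (1). Part (2) follows from the definition of richness.

For (3), attach a witnessing quadric to each value of $A$ with a non-spread law.
Outside an event of probability $2^{-L}$, such a value forces $s$ to be within
$2^{-L}$ of its quadric. Now apply (2) with $b\ll2^{(N-1)L}$.
\end{proof}

\section{Spreading along the centralizer}

\subsection{A lower bound for the number of unstable leaves}
A $\rho$-\emph{tube} is a subset of $X$ of the form
$\{u(s)gy:\|s\|\le1,\ |g|\le2^{-\rho}\}$.

\begin{theorem}\label{tcentre}
Let $N-1<\kappa\le N$ and $\eta_0>0$. There is $\eps>0$, depending only on
$m,n,\kappa,\eta_0$, with the following property. Along a sequence $T\to\infty$, let
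$x\in X$ and let $Y$ be $(\kappa,\eps,T)$-regular. Assume that $z_t=z_t(Y)$ lies in a
fixed compact set for $0\le t\le T$. If $\mathcal T$ is a union of at most
$2^{(d-\eta_0)\rho}$ $\rho$-tubes, then $\PP(z_{T-\rho}\in\mathcal T)\to0$.
\end{theorem}

\begin{proof}
Conditioning on an event of probability $\gg1$ preserves regularity. So we assume
that $z_{T-\rho}\in\mathcal T$ surely, and derive a contradiction. We may assume
$\eta_0<1$. Put $\eta=\eta_0/4$ and $i^*=T-2\rho$. There are four steps.

\smallskip\noindent\textbf{Step one}: Partitions.
Take $r_0$ much smaller than the injectivity radius of the compact set, and an
ordered finite $r_0$-net in it. Choose a radius uniformly in $[r_0,2r_0]$. The
\emph{box} of $z$ is the first net point $y$ within that radius of $z$. There are
unique coordinates near the identity with
\[
z=\bar u(S)\,p\,y=u(s)\,q\,y,\qquad p\in P^+,\quad q\in P^- .
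\]
On $\g_\pm$ and $\mathfrak p^\pm$ we use dyadic grids translated by uniformly random
vectors. Let
\[
\cR_k(z)=(y,D_k(\log p)),\qquad \cQ_k(z)=(y,D_k(\log q)).
\]
Conditional laws and information functions are computed with the radius and grids
frozen. Probabilities and expectations include an average over them. For a given
point $z$, the probability that a perturbation of size $\zeta$ can change its box is
$O(\zeta)$. The same bound holds for the probability that a perturbation of size
$\zeta2^{-k}$ of a coordinate can change its cube of level $k$. We call this
property \emph{padding}.

For $0\le L\le\rho$ the two variables
\[
\big(\cQ_\rho(z_{i+\rho}),D_L(s(z_{i+\rho}))\big)\quad\text{and}\quad
\big(\cR_\rho(z_{i+L}),D_L(S(z_{i+L}))\big)
\]
determine each other up to $O(1)$ possibilities. Indeed, the first locates
$z_{i+\rho}$ with precision $(2^{-L},2^{-\rho},2^{-\rho})$ in the directions
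$(U^+,G^0,U^-)$. Conjugation by $a_{L-\rho}$ turns this into
$(2^{-\rho},2^{-\rho},2^{-L})$, which is the precision of the second. Put
\begin{gather*}
j_i=I(\cR_\rho(z_i)),\qquad \iota_i^-=I\big(D_L(S(z_i))\,|\,\cR_\rho(z_i)\big),\\
\iota_i^+=I\big(D_L(s(z_{i+\rho}))\,|\,\cQ_\rho(z_{i+\rho})\big).
\end{gather*}
Using the comparison for $L$ and for $0$, we get
\begin{equation}\label{balance}
\EE\,|j_{i+L}-j_i-\iota^+_i+\iota^-_{i+L}|=O(1)
\end{equation}
uniformly in $L$. A tube meets $O(1)$ atoms of $\cQ_\rho$, so our assumption gives
\begin{equation}\label{few}
\EE j_{i^*}\le(d-4\eta)\rho+O(1).
\end{equation}

\smallskip\noindent\textbf{Step two}: A local estimate.
Let $J,M$ be further large integers. In the rest of this proof, $o(1)$ refers to
letting first $T$, then $M$, then $J$, then $L$ tend to infinity. Let $\bar S,\bar s$
be the centres of the level $M$ cubes containing $S,s$. For $0\le i\le i^*$ and
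$2M\le k\le\rho$, define
\begin{align*}
\alpha_{i,k}&=\text{law of }\bar S(z_i)\text{ given }\cR_{k-2M}(z_i),\\
\beta_{i,k}&=\text{law of }\bar s(z_{i+k})\text{ given }\cQ_{k-2M}(z_{i+k}).
\end{align*}
Call $(i,k)$ \emph{exceptional} if both laws are $L$-spread and yet
\begin{equation}\label{heavy}
I\big(\cR_k(z_i)\,|\,\cR_{k-J}(z_i)\big)<(d-\eta)J .
\end{equation}
By Lemma \ref{lswap} below, the mean probability of being exceptional is $o(1)$. This
remains so when $i$ is restricted to a residue class modulo $L$.

\smallskip\noindent\textbf{Step three}: Counting faulty steps.
From now on $i\equiv i^*\pmod L$. Let $B_i$ be the event that
\[
\iota_i^->(N-1+\Delta)L\quad\text{and}\quad j_i<(d-2\eta)\rho .
\]
The sum over $k$ of the left side of \eqref{heavy} is at most $Jj_i$. Hence on $B_i$,
inequality \eqref{heavy} holds for at least $\eta\rho/d-2M$ values of $k$. For each of
them, either $(i,k)$ is exceptional or one of the two laws is not $L$-spread.

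Suppose $\alpha_{i,k}$ is not $L$-spread. Outside an event of probability $2^{-L}$,
$S(z_i)$ then lies in one of $O(2^{(N-1)L})$ cubes of level $L$ determined by
$\cR_\rho(z_i)$. By \eqref{info}, this case meets $B_i$ with probability
$O(2^{-\Delta L})$.

When $Y$ ranges over a cube of level $t$, the point $z_t$ ranges over a bounded piece
of one $U^+$-orbit. So $(y,q,s+2^tY)$ takes $O(1)$ values there. By
Lemma \ref{lrich}(3), the probability that $i+k$ is rich and $\beta_{i,k}$ is not
$L$-spread is $O(2^{-\Delta L})$. By Lemma \ref{lrich}(1), the expected number of
poor times is at most $(2\eps/\Delta+o(1))T$. Altogether the mean of $\PP(B_i)$ over
$i$ is at most $2d\eps/(\eta\theta\Delta)+o(1)$.

Similarly, Lemma \ref{lrich}(2) gives
\[
\PP\big(\iota_i^+<(N-1+2\Delta)L,\ i+\rho\text{ rich}\big)\ll2^{-\Delta L}.
\]
Call the step from $i$ to $i+L$ \emph{faulty} if $\iota_i^+<(N-1+2\Delta)L$ or
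$B_{i+L}$ holds. The expected number of faulty steps up to $i^*$ is at most
$(C_1\eps+o(1))T/L$, where $C_1=C_1(m,n,\kappa,\eta)$.

\smallskip\noindent\textbf{Step four}: Conclusion.
Let $i_0$ be the last index $i\le i^*$ with $j_i\ge(d-2\eta)\rho$, or the first index
if there is none. In both cases, by the choice of $\theta$,
\[
j_{i_0}+\Delta(i^*-i_0)\ge(d-2\eta)\rho .
\]
Every later step that is not faulty has $\iota^+_i-\iota^-_{i+L}\ge\Delta L$. For the
faulty ones we use $\iota_i^+\ge0$ and $\EE(\iota^-_{i+L}-NL)_+=O(1)$. We add up the
steps after $i_0$, and bound the errors in \eqref{balance} by their sum over all
steps. This gives
\[
\EE j_{i^*}\ge(d-2\eta)\rho-\big((N+1)C_1\eps+o(1)\big)T .
\]
If $(N+1)C_1\eps<\eta\theta$, this contradicts \eqref{few}.
\end{proof}

\subsection{Proof of the local estimate}

\begin{lemma}\label{lswap}
For fixed $L$, the mean over $(i,k)$ of $\PP((i,k)\text{ is exceptional})$ tends to
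$0$ when first $T$, then $M$, then $J$ tend to infinity.
\end{lemma}

\begin{proof}
Here $o(1)$ refers to $T\to\infty$ followed by $M\to\infty$, with $J$ fixed. For fixed
$i$, consider the mutual information of $\bar S(z_i)$ and $\cR_{k+2M}(z_i)$ given
$\cR_{k-2M}(z_i)$. By the chain rule its sum over $k$ is $O(M^2)$. The same holds for
$\bar s$ and $\cQ$ at each fixed time. By Pinsker's inequality, after discarding a
vanishing proportion of the pairs $(i,k)$, the laws $\alpha=\alpha_{i,k}$ and
$\beta=\beta_{i,k}$ change by $o(1)$ in expected total variation when the level
$k-2M$ is replaced by $k+2M$. Fix such a pair and put $t=i+k$.

Let $b=\lceil2^{(2-\eta/d)J}\rceil$. Given $Y$, draw independent samples
$S_1,\dots,S_{2b}$ from $\alpha$ and $s_1,\dots,s_{2b}$ from $\beta$. To
\emph{swap with $S_j$} means the following. We resample $Y$ conditionally on keeping
$\cR_{k+2M}(z_i)$ and on $\bar S(z_i)$ taking the value $S_j$. We then store the old
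value of $\bar S(z_i)$ in place of $S_j$. If the condition has probability zero, we
do nothing. To \emph{swap with $s_j$} is defined in the same way, using
$\cQ_{k+2M}(z_t)$ and $\bar s(z_t)$.

We first describe the geometric effect. Write $S,p$ for the coordinates of $z_i$ and
$s,q$ for those of $z_t$, with primes for the new values. A swap with $S_j$ gives
$z_i'=\bar u(S')g\bar u(-S)z_i$, where $g\in P^+$ and $|g|\ll2^{-k-2M}$. Conjugating
by $a_k$, we see that $s$ changes by $O(2^{-2M})$ and $q$ by $O(2^{-k})$. A swap with
$s_j$ gives
\[
z_i'=u(2^{-k}s')\,(a_{-k}ga_k)\,u(-2^{-k}s)\,z_i,\qquad
g\in P^-,\quad |g|\ll2^{-k-2M}.
\]
For $v\in\g_+$ we have $\mathrm{Ad}(\bar u(-S))v\equiv v+[v,S]$ modulo $\g_-$. So $S$
changes by $O(2^{-2M})$, and
\begin{equation}\label{shear}
p'=\exp\Big(2^{-k}\big(s'-s+[s'-s,S]+O(2^{-2M})\big)\Big)\,p .
\end{equation}
By padding, with probability $1-o(1)$ a swap changes neither box, neither of
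$\alpha,\beta$, and only the intended one of $\bar S,\bar s$.

Each swap changes the joint law of $Y$ and the samples by $o(1)$ in total variation.
Indeed, if $S_j$ were drawn from the law of $\bar S$ given $\cR_{k+2M}$, the swap would
preserve the law of $(Y,S_j)$ exactly. The law of the other samples depends only on
$\alpha$ and $\beta$. The case of $s_j$ is symmetric. We may therefore perform $8b$
swaps in succession, with total error $o(1)$.

Swap with $s_j,S_j,s_j,S_j$ in this order. With probability $1-o(1)$ this restores
$\bar s$ and $\bar S$. By \eqref{shear} it multiplies $p$ on the left by
$\exp(2^{-k}(\xi_j+o(1)))$, where
\[
\xi_j=[s_j-\bar s,\ \bar S-S_j]\in\g_0 .
\]
The order $S_j,s_j,S_j,s_j$ produces $-\xi_j$. Use the first order for $j\le b$ and
the second for $j>b$. We obtain a sample $Y'$, with the law of $Y$ up to $o(1)$, for
which with probability $1-o(1)$
\[
p'=\exp\big(2^{-k}(\xi+o(1))\big)p,\qquad \xi=\sum_{j\le b}(\xi_j-\xi_{b+j}).
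\]

Given $Y$, the summands are bounded, centred, independent and identically
distributed. If $\alpha,\beta$ are $L$-spread, the differences of points of their
supports span $\g_-$ and $\g_+$. Since $[\g_+,\g_-]=\g_0$, no nonzero linear
functional of $\xi_j$ is then constant. By compactness, the covariance of $\xi_j$ is
bounded below in terms of $L$. By Esseen's concentration inequality \cite{Es}, $\xi$
then lies in any given unit ball with probability
$O_L(b^{-d/2})=O_L(2^{-(d-\eta/2)J})$.

On the other hand $\EE\|\xi\|^2\ll b$ and $2^{-J}\sqrt b\to0$. By padding, $Y'$ has the
same value of $\cR_{k-J}(z_i)$ as $Y$ with probability tending to $1$. Within that
atom, at most $2^{(d-\eta)J}$ atoms of $\cR_k$ satisfy \eqref{heavy}. Each of them
confines $\xi$ to a ball of radius $O(1)$. So the probability that $(i,k)$ is
exceptional for $Y'$ is $O_L(2^{-\eta J/2})$ plus terms tending to $0$. The same then
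holds for $Y$.
\end{proof}

\section{Cantor sets attached to diagonal actions}\label{schain}

Let $\Omega\subset X$ be compact and invariant, and let $r>0$ be small in terms of
$\Omega$. We concatenate orbit segments in $\Omega$, as in the usual construction of
horseshoes. Errors in the direction of $G^0$ are not contracted, so we make them
summable.

\begin{definition}\label{dchain}
A \emph{chain} consists of points $v_j\in\Omega$ and radii $r_j\ge0$ $(j\ge0)$ with
$\sum r_j\le r$, integers $0=t_0<t_1<\cdots$, an element $g_*\in G$ with $|g_*|\le r$,
and nonempty sets $\Psi_j\subset G$ $(j\ge1)$. With $l_j=t_j-t_{j-1}$, each
$\psi\in\Psi_j$ must have the form
\begin{equation}\label{psi}
\begin{gathered}
\psi=g^{-1}a_{-l_j}g',\qquad |g|\le r_{j-1},\quad |g'|\le r_j,\\
gv_{j-1}\in\Omega,\qquad a_{l_j}gv_{j-1}=g'v_j .
\end{gathered}
\end{equation}
\end{definition}

Note that $\psi v_j=v_{j-1}$. The base point of the chain is $x=g_*v_0$. On
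$\Sigma=\prod_j\Psi_j$ let $\nu$ be the product of the uniform measures, and put
\[
Y=\lim_jg_*\psi_1\cdots\psi_j\cdot0,\qquad \Pi(t)=\prod_{t_j\le t}|\Psi_j| .
\]

\begin{lemma}\label{lchain}
The following hold, with constants independent of $r$ and of the chain.
\begin{enumerate}
\item Each $\psi\in\Psi_j$ equals $u(p(\psi))a_{-l_j}q$ with $q\in P^-$ and
$\|p(\psi)\|,|q|\ll r_{j-1}+r_j$. For distinct $\psi,\psi'\in\Psi_j$ we have
$\|p(\psi)-p(\psi')\|\gg2^{-l_j}$.
\item Each product $\psi_{i+1}\cdots\psi_j$ equals $u(p)a_{t_i-t_j}q$ with $q\in P^-$
and $\|p\|,|q|\ll r$. For $i=0$ the same holds with $g_*$ in front. The limit $Y$
exists. If two sequences first differ at $j$, then
$2^{-t_j}\ll\|Y-Y'\|\ll2^{-t_{j-1}}$.
\item $\dist(z_t(Y),\Omega)\ll r$ for all $t\ge0$.
\item $|\Psi_j|\ll_\eps2^{(h(\Omega)+\eps)l_j}$ for each $\eps>0$. Two orbit segments
$(a_tgv_{j-1})_{0\le t\le l_j}$ that give the same $\psi$ stay within
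$O(r_{j-1}+r_j)$ of each other.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugation by $a_t$, $t\ge0$, does not increase the Euclidean norm of $q-I$ for
$q\in P^-$. Write $g^{-1}=u(p_1)q_1$ and $(a_{l_j}q_1a_{-l_j})g'=u(p_2)q$, with
$q_1,q\in P^-$. This gives the form in (1), with $p(\psi)=p_1+2^{-l_j}p_2$. The element
\[
\psi^{-1}\psi'=q^{-1}u\big(2^{l_j}(p(\psi')-p(\psi))\big)q'
\]
fixes $v_j$. So it is either trivial or bounded away from $e$, which proves (1).

Multiply $u(p)a_{-t}q$ on the right by $\psi_j$. This adds $2^{-t}q\cdot p(\psi_j)$ to
$p$. It increases the norm of $q-I$ by $O(r_{j-1}+r_j)$, as long as $q$ is near $e$.
Induction gives the form in (2) and the existence of $Y$. If
$g_*\psi_1\cdots\psi_{j-1}=u(p)a_{-t_{j-1}}q$, then
\[
Y=p+2^{-t_{j-1}}q\cdot Y_j,\qquad
Y_j:=\lim_k\psi_j\cdots\psi_k\cdot0=p(\psi_j)+O(r2^{-l_j}).
\]
Together with (1), this gives the distance bounds. It also gives
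\[
z_{t_{j-1}}(Y)=\tilde q\,u(p_1-Y_j)\,q_1\,gv_{j-1},\qquad
\tilde q=u(-q\cdot Y_j)\,q\,u(Y_j)\in P^-,
\]
where $g,p_1,q_1$ belong to $\psi_j$. Here $|\tilde q|,|q_1|\ll r$ and
$\|p_1-Y_j\|\ll r2^{-l_j}$, so (3) follows.

Two segments, with data $g,g'$ and $\tilde g,\tilde g'$, give the same $\psi$ exactly
when $a_{l_j}\tilde gg^{-1}a_{-l_j}=\tilde g'g'^{-1}$. In that case all intermediate
conjugates of $\tilde gg^{-1}$ have size $O(r_{j-1}+r_j)$. Conversely, the identity
holds if the segments stay much closer than the injectivity radius at all integer
times. Thus distinct elements of $\Psi_j$ give separated segments, and (4) follows.
\end{proof}

By the separation in (2), for every cube $D$ of level $t$ and all $i<j$,
\begin{equation}\label{nucube}
\nu(Y\in D)\ll\Pi(t)^{-1},\qquad |\Psi_{i+1}|\cdots|\Psi_j|\ll2^{N(t_j-t_i)} .
\end{equation}

\begin{lemma}\label{linner}
Let $h=h(\Omega)>0$ and $0<\eps<h$. There is a chain with $l_j\le\eps t_{j-1}$ and
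$|\Psi_j|\ge2^{(h-\eps)l_j}$ for all large $j$.
\end{lemma}

\begin{proof}
Put $t_1=1$, $t_j=\lceil(1+\eps/2)t_{j-1}\rceil$ and $r_j=2^{-j-1}r$. Cover $\Omega$ by
$2^{O(j+1)}$ balls of radius $r_j$ centred in $\Omega$. For $z\in\Omega$ let $v_j(z)$
be the centre of a ball containing $a_{t_j}z$. Let $\Psi_j(z)\neq\emptyset$ be the set
of all elements \eqref{psi} for these centres. Let $\Omega_j$ be the set of $z$ with
$|\Psi_j(z)|<2^{(h-\eps)l_j}$.

By Lemma \ref{lchain}(4), for any fixed radius and all large $j$, the number of Bowen
balls of length $t_j$ needed to cover $\Omega_j$ is at most
\[
2^{(h+o(1))t_{j-1}}\,2^{O(j)}\,2^{(h-\eps)l_j}\le2^{(h-c)t_j}.
\]
Here $c\in(0,h)$ does not depend on the radius. So $\limsup\Omega_j$ has Bowen entropy
at most $h-c$. The Bowen entropy of $\Omega$ is $h$ by \cite{Bo}. Hence some
$z\in\Omega$ lies in only finitely many $\Omega_j$, and it provides the chain.
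\end{proof}

\section{Equidistribution of conditioned expanding measures}

\subsection{Statement}
In this section $K$ satisfies OSC. Put $\delta=\dim K$ and
$\lambda_{\min}=\min|\lambda_i|$. A \emph{copy} of $K$ is a set $K'=\lambda K+c$ with
$\lambda_{\min}\le|\lambda|\le1$ and $c$ in a fixed bounded set. It is generated by
maps with the same ratios, which we again call $f_i$. Let $\mu$ be the Bernoulli
measure with weights $|\lambda_i|^\delta$ on infinite words $\omega$, and let
$Y^*\in K'$ be the point coded by $\omega$. Let $\omega|t$ be the shortest prefix
whose ratio $\lambda_{\omega|t}$ has absolute value at most $2^{-t}$.

We use three standard facts. There are $O(2^{\delta t})$ words with ratio comparable
to $2^{-t}$ in absolute value. A ball of radius $2^{-t}$ meets $f_{\omega|t}(K')$ for
$O(1)$ prefixes $\omega|t$. If the ball is centred in $K'$ and $t\ge0$, it contains
$Y^*$ with probability comparable to $2^{-\delta t}$.

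Let $W(v)=(1+\|v\|)^{-N-2}$. Given a chain, a copy $K'$ and a set
$\Sigma'\subset\Sigma$ of positive measure, define for $t\in\Z$
\begin{equation}\label{Z}
Z(t)=\int_{\Sigma'}\int W\big(2^t(Y-Y^*)\big)\,d\mu\,d\nu .
\end{equation}
For a time $T$, put
\[
V=2^T(Y-Y^*),\qquad d\PP=Z(T)^{-1}\,W(V)\,1_{\Sigma'}\,d\mu\,d\nu .
\]

\begin{theorem}\label{tequi}
Let $N-1<\kappa\le N$. There is $\eps=\eps(m,n,\kappa)>0$ with the following
property. Fix $K$, $\Omega$ and a small $r$. Along a sequence $T\to\infty$ take
chains, copies $K'$, and sets $\Sigma'$ determined by the $\psi_j$ with $t_j\le T/2$.
Assume, with constants independent of $T$, that
\begin{itemize}
\item[(H1)] $l_j\le\eps T$ whenever $t_{j-1}\le T$;
\item[(H2)] $Z(T-j)\ll2^{(N+1)j}Z(T)$ for all $j\ge0$;
\item[(H3)] for each $R$, the set of points of $Y(\Sigma)$ within $R2^{-T}$ of $K'$ is
$(\kappa,\eps,T)$-thin;
\item[(H4)] $\PP(Y\in D)\ll2^{-(\kappa-\eps)T}$ for all cubes $D$ of level $T$.
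\end{itemize}
Then the law of $V$ converges to $W(v)\,dv/\int W$. In particular
$Z(T\pm1)/Z(T)\to2^{\mp N}$.
\end{theorem}

The last assertion follows by testing against the bounded continuous functions
$W(2^{\pm1}v)/W(v)$. By (H2), for $j\ge0$,
\begin{equation}\label{tight}
\PP(2^{j}<\|V\|\le2^{j+1})\ll2^{-(N+2)j}Z(T-j)/Z(T)\ll2^{-j}.
\end{equation}
So $V$ is tight. For large $R$, the matrix $Y$ is $(\kappa,\eps,T)$-regular under
$\PP_R=\PP(\,\cdot\mid\|V\|\le R)$.

\subsection{Proof of the theorem}
Fix a bounded Lipschitz function $\chi$, put $\bar\chi=\int\chi W/\int W$, and let
$\eta>0$. We show in three steps that $|\EE\chi(V)-\bar\chi|\ll\eta$ for large $T$.
Three lemmas are stated on the way and proved in Section \ref{slemmas}.

\smallskip\noindent\textbf{Step one}: Pasts and futures.
Let $0\le k\le\rho$ and $t=T-k$. Let $j$ satisfy $t_{j-1}\le t<t_j$, and let $p^*$ be
the corner of $D_{t-t_{j-1}}(p(\psi_j))$. At time $t$ we define
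\begin{itemize}
\item the \emph{label} $(\lambda_{\omega|t},p^*)$;
\item the \emph{past} $\pi_t=(\omega|t,\psi_1,\dots,\psi_{j-1},p^*)$;
\item the \emph{future} $\varphi_t$, consisting of $\lambda_{\omega|t}$, the letters of
$\omega$ after $\omega|t$, and $\psi_j,\psi_{j+1},\dots$
\end{itemize}
The label is a function of the past, and also of the future. It takes at most
$T^{O(1)}2^{N\eps T}$ values. Under $\mu\times\nu|_{\Sigma'}$, past and future are
independent given the label. Write
\begin{equation}\label{qt}
g_*\psi_1\cdots\psi_{j-1}\,u(p^*)\,a_{t_{j-1}-t}=u(p_t)a_{-t}q_t,\qquad
q_t\in P^-,\quad|q_t|\ll r .
\end{equation}
Then $Y=p_t+2^{-t}s_t$ with $s_t=q_t\cdot\tilde s_t$, where
$\tilde s_t=2^{t-t_{j-1}}(Y_j-p^*)$ and $Y_j$ is as in the proof of
Lemma \ref{lchain}. Consequently
\begin{equation}\label{V}
V=2^k\big(c_t+q_t\cdot\tilde s_t-s_t^*\big),\qquad z_t(Y)=u(-s_t)\,q_t\,y_t .
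\end{equation}
Here $c_t=2^t(p_t-f_{\omega|t}(0))$ and $q_t$ are functions of the past. The matrices
$\tilde s_t$ and $s_t^*=2^t(Y^*-f_{\omega|t}(0))$ are bounded functions of the future.
The point $y_t=a_{t-t_{j-1}}u(-p^*)v_{j-1}$ is a function of the label. On the event
$\|V\|\le R$, the cube $D_t(Y)$ determines $\pi_t$ up to $O_R(1)$ possibilities, by OSC
and Lemma \ref{lchain}(2).

\smallskip\noindent\textbf{Step two}: An approximate filtration.
Fix an integer $J$ and a randomly translated dyadic grid on $\mathfrak p^-$. As before,
we condition with the grid frozen and then average over it. Let $\cG_k$ be the
$\sigma$-algebra generated by $\varphi_t$ and $D_{k+J}(\log q_t)$. Let $\log\bar q$ be
the corner of this cube, and put
\[
w_k=2^k\log(q_t\bar q^{-1})\in\mathfrak p^-,\qquad \chi_k=\EE[\chi(V)|\cG_k].
\]
Thus $\|w_k\|\ll2^{-J}$.

\begin{lemma}\label{lfilt}
Let $t'=t-M\ge T-\rho$ with $M\ge1$.
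\begin{enumerate}
\item The future $\varphi_t$ is a function of $\varphi_{t'}$. Given $\varphi_{t'}$,
the element $q_t$ is an $O(1)$-Lipschitz function of $q_{t'}$. Conversely, suppose two
values of $q_t$ differ by a left factor $\exp(w^0+w^-)$ with $w^0\in\g_0$,
$w^-\in\g_-$, $\|w^0\|\le\zeta$ and $\|w^-\|\le2^{-M}\zeta$, where $\zeta$ is small.
Then the values of $q_{t'}$ differ by $O(\zeta)$. The constants do not depend on $M$.
\item If $k\ge3\eps T$ and $T$ is large in terms of $M$, then $\cG_k$ determines all
the $\psi_i$ occurring in $\varphi_{t'}$.
\end{enumerate}
\end{lemma}

By (1) and the randomness of the grid,
\begin{equation}\label{nested}
\begin{gathered}
\text{the atom of $\cG_k$ is determined by the atom of $\cG_{k+M}$}\\
\text{outside an event of probability $O(2^{-M})$.}
\end{gathered}
\end{equation}

Let $L,M$ be large. Call $k$ \emph{wide} if the law of $w_k$ given $\cG_k$ gives mass
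at most $1-2^{-M}$ to the open $2^{-2M-J}$-neighbourhood of every translate in
$\mathfrak p^-$ of every proper subspace of $\g_0$. Call $k$ \emph{good} if it is wide
and the law of $s_t$ given $\pi_t$ is $L$-spread. Let $\mathcal K$ be the set of
integers in $[3\eps T,\rho]$.

\begin{lemma}\label{ldrift}
If $J$ is large in terms of $\chi$ and $\eta$, then for all fixed $L,M$
\[
\frac1{|\mathcal K|}\sum_{k\in\mathcal K}
\PP\big(k\text{ is good},\ |\chi_k-\bar\chi|\ge\eta\big)\longrightarrow0 .
\]
\end{lemma}

\begin{lemma}\label{lgood}
Let $\eps$ be small in terms of $m,n,\kappa$. There is $c_0=c_0(m,n,\kappa)>0$ such
that, given $J$ and $\eta$, one can choose $L,M$ with the following property. For large
$T$, with probability at least $1-\eta$, at least $c_0\rho$ elements of $\mathcal K$
are good.
\end{lemma}

\smallskip\noindent\textbf{Step three}: Conclusion.
Choose $J,L,M$ by these lemmas, and then an integer $b$ with $(1-c_0/2)^b<\eta$. Pick
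$b$ independent uniform elements of $\mathcal K$ and order them as
$k_1\le\dots\le k_b$. Let $A_i$ be the event that $i$ is the first index with
$|\chi_{k_i}-\bar\chi|<\eta$. By the two lemmas, $\bigcup A_i$ has probability at least
$1-2\eta-o(1)$.

The gaps between the $k_i$ tend to infinity in probability. By \eqref{nested}, once the
$k_i$ are given, $A_i$ differs from a $\cG_{k_i}$-measurable event by a set of mean
probability $o(1)$. Therefore
\[
\big|\EE[(\chi(V)-\bar\chi)1_{A_i}]\big|
=\big|\EE[(\chi_{k_i}-\bar\chi)1_{A_i}]\big|+o(1)\le\eta\,\PP(A_i)+o(1).
\]
Summing over $i$ proves Theorem \ref{tequi}. \qed

\subsection{Proof of lemmas}\label{slemmas}

\begin{proof}[Proof of Lemma \ref{lfilt}]
The first assertion is clear. By Lemma \ref{lchain}, the element \eqref{qt} at time $t$
is the one at time $t'$ multiplied on the right by $u(\hat p)a_{-M}\hat q$. Here
$\hat p=O(1)$, $\hat q\in P^-$ and $|\hat q|\ll r$, and both depend only on
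$\varphi_{t'}$. So
\[
q_t=a_Mq''a_{-M}\,\hat q,\qquad q''=u(-q_{t'}\cdot\hat p)\,q_{t'}\,u(\hat p).
\]
The map $q_{t'}\mapsto q''$ is uniformly bi-Lipschitz near $e$, because its derivative
at $e$ is bounded and unipotent. This proves (1).

For (2) we may assume $t_{j-1}>t'$. Let $q^{(i)}$ be the $P^-$-factor of
$g_*\psi_1\cdots\psi_i$. As in (1), $\cG_k$ determines $q^{(j-1)}$ up to $O(2^{M-k})$.
For every $i$,
\[
u\big(-q^{(i-1)}\cdot p(\psi_i)\big)\,q^{(i-1)}v_{i-1}=a_{-l_i}q^{(i)}v_i ,
\]
and the group element on the left has size $O(r)$. So if $q^{(i)}$ is known up to
$\zeta$, then $q^{(i-1)}$ and $p(\psi_i)$ are known up to $O(2^{l_i}\zeta)$. We apply
this at most $M$ times, to blocks of total length at most $M+\eps T$. All errors are
$O_M(2^{\eps T-k})=o(2^{-\eps T})$. By Lemma \ref{lchain}(1) and (H1), this determines
the $\psi_i$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ldrift}]
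Take $k$ uniformly random in $\mathcal K$.

\emph{Asymptotic independence.} Let $F_1,F_2$ be bounded Lipschitz functions, and put
$e_k=\EE[F_1(V)|\cG_k]$. By \eqref{nested}, for fixed $M'$,
\[
\|e_{k+M'}-e_k\|_2^2=\|e_{k+M'}\|_2^2-\|e_k\|_2^2+O(2^{-M'}).
\]
The mean over $k$ telescopes to $O(2^{-M'})+o(1)$. Let $\Gamma$ be the conditional
covariance of $F_1(V)$ and $F_2(w_k)$ given $\cG_k$. By Lemma \ref{lfilt}(1) and
\eqref{nested}, $F_2(w_k)\operatorname{sgn}\Gamma$ is within $O(2^{-M'})$ in $L^1$ of a
bounded $\cG_{k+M'}$-measurable function. Hence
\[
\EE|\Gamma|=\EE\big[(F_1(V)-e_k)F_2(w_k)\operatorname{sgn}\Gamma\big]
\ll\|e_{k+M'}-e_k\|_1+2^{-M'} .
\]
Since $M'$ is arbitrary, $\Gamma\to0$ in probability.

\emph{Passage to a limit.} Given $\pi_t$, draw a second past $\pi'$ from
$\mu\times\nu|_{\Sigma'}$, conditioned to have the same label and the same cube
$D_{k+J}(\log q_t)$. Let $\Lambda$ be the law of
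\[
(v,w)=\big(2^k(c_t'-c_t),\ w_k'-w_k\big),
\]
rescaled so that $W(v)\Lambda$ is a probability measure. Let $\beta$ be the $\PP$-law of
$s_t$ given $\pi_t$. Neither $\Lambda$ nor $\beta$ depends on the future. By \eqref{V},
replacing $\pi_t$ by $\pi'$ while keeping the future changes $V$ into
$V+v+w(s_t)+O(2^{-k})$.

Let $\Theta$ be the conditional $\PP$-law of $(V,w_k)$ given $\cG_k$, with the second
coordinate translated by $-w_k$. Past and future are independent given the label under
the unweighted measure. So $\Theta$ is obtained as follows: push $\Lambda$ forward by
\begin{equation}\label{push}
(v,w)\mapsto\big(V+v+w(s_t)+O(2^{-k}),\ w\big),
\end{equation}
multiply by $W$ of the first coordinate, and normalize.

By \eqref{tight}, the random measures $\Theta$ are tight. When $\|V\|\le R$, the weight
just used is comparable to $W(v)$. So the random measures $W(v)\Lambda$ are tight too.
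Pass to a subsequence along which $(W(v)\Lambda,\beta,V,s_t)$ converges in law, and
denote the limit by $(W(v)\Lambda,\beta,V,s_0)$. Then $\Theta$ converges jointly, to the
measure defined by \eqref{push} without the error term. The law of $s_0$ given
$(\Lambda,\beta)$ is $\beta$. By the first part, the limit $\Theta$ is almost surely a
product measure.

Let $\Lambda^s$ be the image of $\Lambda$ under $(v,w)\mapsto(v+w(s),w)$. We have shown
that, almost surely, $\Lambda^s$ is a product for $\beta$-almost every $s$. This is a
closed condition on $s$. So almost surely $s_0\in\supp\beta$, and
\[
\Lambda^s=\vartheta_s\otimes\alpha_s\qquad\text{for all }s\in\supp\beta ,
\]
with $\int W\,d\vartheta_s<\infty$. The event in the lemma is a closed condition on
$(\Theta,\beta)$. It therefore suffices to prove $|\int\chi\,d\Theta-\bar\chi|<\eta$
under two assumptions: $\supp\beta$ lies in no quadric, and the support $A$ of the
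$w$-marginal lies in no translate of a proper subspace of $\g_0$.

\emph{The drift.} Let $s\in\supp\beta$. The measure $\Lambda^s$ is the image of
$\Lambda^{s_0}$ under the shear by $w(s)-w(s_0)$. By uniqueness of disintegration, the
translate of $\vartheta_{s_0}$ by $w(s)-w(s_0)$ is proportional to $\vartheta_s$ for
almost every $w$. By continuity this holds for all $w\in A$. Hence $\vartheta_{s_0}$ is
proportional to its translate by each vector
\begin{equation}\label{drift}
w(s)-w(s_0),\qquad w\in A-A,\quad s\in\supp\beta .
\end{equation}
The constant of proportionality is $1$. Otherwise $\vartheta_{s_0}$ would grow
exponentially, which contradicts $\int W\,d\vartheta_{s_0}<\infty$.

The vectors \eqref{drift} span $M_{m,n}$. Suppose instead that a nonzero functional
$\ell(s)=\operatorname{tr}(Bs)$ kills them. For $w\in A-A$, the polynomial $\ell(w(s))$
has degree at most $2$ and is constant on $\supp\beta$. So it is constant, and it
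vanishes because $w(0)=0$. By \eqref{field}, $\operatorname{tr}(BsCs)=0$ for all $s$,
where $C$ is the lower left block of $w$. Taking $s=\mathbf x\mathbf y^{\mathsf T}$ gives
$(\mathbf y^{\mathsf T}B\mathbf x)(\mathbf y^{\mathsf T}C\mathbf x)=0$ identically, so
$C=0$. Thus $A-A$ lies in $\{w\in\g_0:\ell\circ w=0\}$. This subspace is proper, since
it omits the field $w(s)=s$. That contradicts the assumption on $A$.

So $\vartheta_{s_0}$ is invariant under a lattice with a basis of vectors of length
$O(2^{-J})$. Since $\chi$ and $\log W$ are Lipschitz, summing over its fundamental
domains gives $\int\chi\,d\Theta=\bar\chi+O(2^{-J})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lgood}]
Given $\varphi_T$, the $\sigma$-algebra $\cG_k$ has finitely many atoms. Put
$I_k=I(\cG_k|\varphi_T)$.

\emph{A lower bound.} We claim that
\begin{equation}\label{lower}
I_\rho\ge(d+\kappa-3\Delta)\rho\quad\text{with probability }1-o(1).
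\end{equation}
Let $t=T-\rho$. Let $A$ consist of the label at time $t$ and $D_{\rho+J}(\log q_t)$. Let
$B$ be the data that extend $\pi_t$ to $\pi_T$, namely the new letters, the new $\psi_i$
and the final $p^*$. Both are $\cG_\rho$-measurable. If \eqref{lower} fails, then along
a subsequence $(A,B)$ lies with probability $\gg1$ in a set of at most
$2^{(d+\kappa-3\Delta)\rho}$ values that depends on $\varphi_T$.

By \eqref{V}, $V=c_T+O(1)$. So the conditional laws of $\pi_T$ given two futures with
the same label are comparable. The pair $(A,B)$ is a function of $\pi_T$. Hence we may
let the set depend only on the label at time $T$, and then take the union over labels.
If $N\eps<\Delta\theta$, we obtain, for a suitable grid, a fixed set $\mathcal E$ with
\[
|\mathcal E|\le2^{(d+\kappa-2\Delta)\rho},\qquad \PP((A,B)\in\mathcal E)\gg1 .
\]
By \eqref{tight}, also $\PP_R((A,B)\in\mathcal E)\gg1$ for a fixed large $R$.

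At most $2^{(d-\Delta)\rho}$ values of $A$ have more than $2^{(\kappa-\Delta)\rho}$
partners $B$ in $\mathcal E$. By \eqref{V}, each value of $A$ confines $z_t(Y)$ to $O(1)$
$\rho$-tubes. By Theorem \ref{tcentre} with $\eta_0=\Delta/2$, these values have total
$\PP_R$-probability $o(1)$.

By (H3), $\pi_t$ takes $O(2^{(\kappa+\eps)t})$ values on $\|V\|\le R$. So the rest of
$\mathcal E$ accounts for $O(2^{(\kappa+\eps)t+(\kappa-\Delta)\rho})$ values of $\pi_T$.
By (H4), their total probability is $O(2^{2\eps T-\Delta\rho})=o(1)$ for small $\eps$.
This contradiction proves \eqref{lower}.

\emph{An upper bound.} Let $k,k+M\in\mathcal K$ and $t=T-k$. By Lemma \ref{lfilt}, given
$\cG_k$, the atom of $\cG_{k+M}$ is determined up to $O(1)$ possibilities by two pieces
of data. The first is the word between $\omega|(t-M)$ and $\omega|t$, which takes
$O(2^{\delta M})$ values. The second is the cell containing $w_k$ in a grid of mesh
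$2^{-M-J}$ along $\g_0$ and $2^{-2M-J}$ along $\g_-$. There are $O(2^{(d+2N)M})$ such
cells. If $k$ is not wide, then $O(2^{(d-1)M})$ of them carry conditional mass at least
$1-2^{-M}$. By \eqref{info},
\[
I_{k+M}-I_k\le I(\cG_{k+M}|\cG_k)\le(\delta+d-1)M+(2N+1)M\,1_{k\text{ wide}}+\Xi_k,
\]
where $\Xi_k\ge0$ and $\EE\,\Xi_k=O(1)$ uniformly in $M$.

We sum over $k$ and divide by $M$. For the last $M$ elements of $\mathcal K$, the same
count gives $\EE(I_\rho-I_k)_+=O(M)$. For the first $M$ elements, counting atoms with
(H1) and \eqref{nucube} gives $I_k\le C_2\eps T$ with probability $1-o(1)$, where
$C_2=C_2(m,n)$. Since $\kappa-\delta+1\ge4\Delta$, it follows from \eqref{lower} that
with probability $1-o(1)$
\[
(2N+1)\,\#\{k\text{ wide}\}\ge\Delta\rho-C_2\eps T-o(T)-M^{-1}\sum_k\Xi_k .
\]
Take $\eps$ small and $M$ large. By Markov's inequality, with probability at least
$1-\eta/2$ there are at least $2c_0\rho$ wide indices, where $c_0=\Delta/(8N+4)$.

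Finally choose $R$ with $\PP(\|V\|>R)<\eta/4$. Apply Lemma \ref{lrich}(1) and (3) to
$\PP_R$, with $A=\pi_t$ and $s=s_t$. For large $L$ and $T$, with probability at least
$1-\eta/2$, the law of $s_t$ given $\pi_t$ is $L$-spread for all but $3\eps T/\Delta$
indices $k\in\mathcal K$. For small $\eps$ this number is less than $c_0\rho$.
\end{proof}

\section{Applications}\label{sappl}

\subsection{The upper bound}
Let $K$ satisfy OSC, and let $\Omega$ be nonempty, compact and invariant. For
$\varrho>0$ consider the $Y\in[0,1)^N$ with
\begin{equation}\label{witness}
\dist(Y,\lambda K+c)\le2^{-l},\qquad
\dist(z_t(Y),\Omega)\le\varrho\quad(0\le t\le l).
\end{equation}
Let $\cN(l,\varrho)$ be the largest number of level $l$ cubes that they meet, over all
$x\in X$, $c\in M_{m,n}$ and $|\lambda|\ge\lambda_{\min}$. Rescaling a dyadic cube to the
unit cube preserves this family of conditions. So $\cN$ is submultiplicative in $l$. Put
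$\kappa_*=\inf_{l,\varrho}l^{-1}\log\cN(l,\varrho)\le N$. For each $\eps_1>0$ there is
then $\varrho>0$ with
\begin{equation}\label{uniform}
\cN(l,\varrho)\ll2^{(\kappa_*+\eps_1)l}\qquad(l\ge0).
\end{equation}
By rescaling and Lemma \ref{lchain}(3), it follows that for small $r$ the set in (H3) is
$(\kappa_*,\eps_1,T)$-thin. The constant depends on $R$, but not on the chain or the copy.

\begin{proposition}\label{pupper}
$\kappa_*\le\max\{N-1,\ \delta+h(\Omega)-N\}$.
\end{proposition}

\begin{proof}
Suppose that $\kappa=\kappa_*>N-1$ and $\kappa\ge\delta+h(\Omega)-N+\gamma$, where
$0<\gamma\le1$. Take $\eps$ from Theorem \ref{tequi}. Let $\eps_1=1/B$, where the integer
$B$ is large in terms of $\eps,\gamma,N$. Choose $r$ as above. Let $T$ be a large multiple
of $B$, and put $t_j=jT/B$ and $r_j=r/(B+1)$ for $0\le j\le B$.

Take $\varrho_T>0$ much smaller than $2^{-T}r$. By the definition of $\kappa_*$, for some
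$x,\lambda,c$ there is a set $F$ of at least $2^{\kappa T}$ points, in distinct cubes of
level $T$, that satisfy \eqref{witness} with $l=T$ and $\varrho=\varrho_T$. For $Y\in F$
choose $g_Y$ with $|g_Y|\le\varrho_T$ and $z_Y=g_Yu(-Y)x\in\Omega$. After discarding all
but a proportion $\gg1$ of $F$, we may assume the following.
\begin{itemize}
\item $F$ has diameter at most $r$.
\item For $0\le j\le B$, all the points $a_{t_j}z_Y$ lie within $r_j$ of one point
$v_j\in\Omega$.
\item $F$ is within $2^{-T}$ of a single cylinder $K'$ of $\lambda K+c$, and $K'$ is a
copy of $K$. This uses OSC.
\end{itemize}
Translating $F$ and $K'$, and changing $x$ accordingly, we arrange that $0\in F$. Then
$x=g_*v_0$ with $|g_*|\le r$.

For $j\le B$ let $\Psi_j$ consist of all elements \eqref{psi}. For $j>B$ continue
trivially, with $l_j=1$, $r_j=0$, $v_j=a_1v_{j-1}$ and $\Psi_j=\{a_{-1}\}$. For $Y\in F$
write $a_{t_j}z_Y=g_jv_j$ with $|g_j|\le r_j$. By injectivity $g_0=g_Yu(-Y)g_*$. The
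elements $\psi_j=g_{j-1}^{-1}a_{-l_j}g_j\in\Psi_j$ therefore satisfy
\[
g_*\psi_1\cdots\psi_B=u(Y)\,g_Y^{-1}\,a_{-T}\,g_B .
\]
So the point coded by this sequence is within $O(2^{-T})$ of $Y$.

By \eqref{uniform}, for $0\le t\le T$ the set $F$ meets $\gg2^{\kappa t-\eps_1T}$ cubes of
level $t$. By \eqref{nucube}, a ball of radius $O(2^{-t})$ about a point of $F$ has
$\nu$-mass $\gg2^{-N\eps_1T}/\Pi(t)$. Its $\mu$-mass is $\gg2^{-\delta t}$. With
$\Sigma'=\Sigma$ we obtain
\begin{equation}\label{Zlow}
Z(t)\gg2^{(\kappa-\delta)t-(N+1)\eps_1T}/\Pi(t)\qquad(0\le t\le T).
\end{equation}
By Lemma \ref{lchain}(4), $\Pi(T)\ll2^{(h(\Omega)+\eps_1)T}$. Hence
$2^{(N-\gamma/2)T}Z(T)\ge2^{\gamma T/4}$ for large $T$. Let $T'$ maximize
$2^{(N-\gamma/2)t}Z(t)$ over integers $t\le T$. Since $Z\le1$, we have
$T'\ge\gamma T/(4N)$.

We apply Theorem \ref{tequi} at time $T'$. Hypothesis (H1) holds because $\eps_1$ is
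small, (H2) holds by maximality, and (H3) was noted above. For (H4), we have
$\int W(2^t(Y-Y^*))\,d\mu\ll2^{-\delta t}$ for every $Y$. So for a cube $D$ of level $T'$,
\begin{equation}\label{H4}
\PP(Y\in D)\ll\frac{2^{-\delta T'}}{\Pi(T')Z(T')} .
\end{equation}
By \eqref{Zlow} this is $\ll2^{-\kappa T'+(N+1)\eps_1T}\le2^{-(\kappa-\eps)T'}$. The
theorem gives $Z(T'-1)/Z(T')\to2^N$. By maximality this ratio is at most
$2^{N-\gamma/2}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}(2)]
Exhaust $\cU$ by compact sets $X_i$, each contained in the interior of the next. Let
$\Omega_i=\bigcap_{t\in\R}a_tX_i$. If $Y\in E(\cU,x)$, then
$\dist(z_t(Y),\Omega_i)\to0$ for some $i$. Fix $i$ and $\eps_1$, and take $\varrho$ as in
\eqref{uniform}. For each $t_0$, the set of $Y\in K$ with
$\dist(z_t(Y),\Omega_i)\le\varrho$ for all $t\ge t_0$ has dimension at most
$\kappa_*+\eps_1$. Now take countable unions and use Proposition \ref{pupper}.
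\end{proof}

\subsection{The lower bound}
We need the following special case of a result of Simmons and Weiss.

\begin{theorem}[{\cite[Theorems 1.1 and 6.4]{SW}}]\label{tsw}
Let $\tau>0$, and let $b_i$ be finitely many matrices whose differences span $M_{m,n}$.
Then every orbit in $X$ of the semigroup generated by the elements $a_\tau u(-b_i)$ is
dense.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{tmain}(1)]
We first reduce to a homogeneous system, as in \cite{PS}. The set $K$ has at least
$2^{(\dim K-o(1))t}$ disjoint cylinders of size comparable to $2^{-t}$, and their ratios
take $t^{O(1)}$ values. Keep those with the most frequent ratio and compose them in
pairs. So, at an arbitrarily small cost in dimension, we may assume that $K$ satisfies
OSC and that all $\lambda_i$ equal $2^{-\tau}$.

It now suffices to fix a compact invariant $\Omega\subset\cU$ with
$\kappa:=\delta+h(\Omega)-N>N-1$, and to prove $\dim(K\cap E(\cU,x))\ge\kappa$. Take
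$\eps$ from Theorem \ref{tequi}. Let $0<\eps_1<\eps/(N+2)$ be small, and put
$\kappa'=\kappa-(2N+6)\eps_1>0$. By Proposition \ref{pupper}, we can choose $r$ so small
that the sets in (H3) are $(\kappa,\eps_1,T)$-thin. By Lemma \ref{lchain}(3), we can also
ensure that $Y(\Sigma)\subset E(\cU,g_*v_0)$ for every chain. Fix the chain given by
Lemma \ref{linner} for $\eps_1$, leaving $g_*$ free.

\smallskip\noindent\textbf{Step one}: An initial position.
Take $g_*=e$ and consider the law of $Y-Y^*$ under $\mu\times\nu$, with $Y^*\in K$. Like
any finite measure on $\R^N$, it has positive lower $N$-density at almost every point.
Let $c$ be such a point, and put $K'=K+c$. For this copy and $\Sigma'=\Sigma$ we have
$Z(t)\gg2^{-Nt}$ for $t\ge0$. So there are arbitrarily large $T_0$ with
\begin{equation}\label{record}
2^{(N+\eps_1)T_0}Z(T_0)>2^{(N+\eps_1)t}Z(t)\qquad\text{for all integers }t<T_0 .
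\end{equation}
We fix one such $T_0$, as large as Step two requires. Each $Z(t)\le1$ is continuous in
$g_*$. So \eqref{record} persists for $g_*$ in an open neighbourhood $\mathcal O$ of $e$.

\smallskip\noindent\textbf{Step two}: Induction.
We claim that for every $g_*\in\mathcal O$,
\begin{equation}\label{claim}
\dim(Y(\Sigma)\cap K')\ge\kappa'/(1+\eps_1).
\end{equation}
Suppose not. A set with diameter in $(2^{-t_{j+1}},2^{-t_j}]$ meets the images of $O(1)$
cylinders $[\psi_1,\dots,\psi_j]$, and $t_{j+1}\le(1+\eps_1)t_j$ for large $j$. So the
sequences with $Y\in K'$ can be covered by a family of cylinders that has at most
$2^{\kappa't_j}$ members of length $j$ for each $j$, and none with $t_j\le T_0$.

Let $\Sigma_T$ be the complement of the union of the members with $t_j\le T/2$. Let
$Z_T$ be the function \eqref{Z} for $\Sigma'=\Sigma_T$, and put $Z^*(T)=Z_T(T)$. Thus
$Z^*(T)=Z(T)$ for $T\le T_0$. We prove by induction that
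\begin{equation}\label{induct}
Z^*(T+1)\ge2^{-N-\eps_1}Z^*(T)\qquad(T\ge T_0).
\end{equation}

By \eqref{record} and the earlier cases of \eqref{induct},
\[
Z_T(T-j)\le Z^*(T-j)\le2^{(N+\eps_1)j}Z^*(T)\qquad(j\ge0).
\]
This gives (H2) for $\Sigma_T$. With $j=T$ it gives $Z^*(T)\gg2^{-(N+\eps_1)T}$. Also
$\Pi(T)\gg2^{(h(\Omega)-\eps_1)(1-\eps_1)T}$. As in \eqref{H4}, it follows that
\begin{equation}\label{atom}
\PP(Y\in D)\ll2^{-(\kappa-(N+2)\eps_1)T}
\end{equation}
for cubes $D$ of level $T$, which gives (H4). Hypotheses (H1) and (H3) hold by
construction. None of the constants depends on $T_0$, on $g_*$ or on the cover. So
Theorem \ref{tequi} gives
\[
Z_T(T+1)=(2^{-N}+o(1))Z^*(T)
\]
as $T\to\infty$, uniformly in these data.

The set $\Sigma_T\setminus\Sigma_{T+1}$ is empty unless $t_j=(T+1)/2$ for some $j$. In
that case it is covered by at most $2^{\kappa't_j}$ cylinders of length $j$. By
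\eqref{tight}, thinness and \eqref{atom}, for every $R\ge1$ its probability is at most
\begin{multline*}
O(R^{-1})+O_R\big(2^{\kappa't_j+(\kappa+\eps_1)(T-t_j)-(\kappa-(N+2)\eps_1)T}\big)\\
=O(R^{-1})+O_R(2^{-\eps_1T/2}).
\end{multline*}
So this probability is $o(1)$, again uniformly. Since $W(2V)\le W(V)$, we get
$Z^*(T+1)\ge(2^{-N}-o(1))Z^*(T)$. This proves \eqref{induct} if $T_0$ was chosen large.

Thus (H2) holds for all $T\ge T_0$. By \eqref{tight}, each $\Sigma_T$ contains a sequence
with $\dist(Y,K')\ll2^{-T}$. The sets $\Sigma_T$ are compact and decreasing. So some
sequence in $\bigcap_T\Sigma_T$ has $Y\in K'$. It is not covered, and this contradiction
proves \eqref{claim}.

\smallskip\noindent\textbf{Step three}: An arbitrary base point.
Translating by $c$, we see from \eqref{claim} that
$\dim(K\cap E(\cU,x'))\ge\kappa'/(1+\eps_1)$ for all $x'$ in the open set
$u(-c)\mathcal Ov_0$. We have
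\[
a_{t+\tau}u(-f_i(Y))=a_tu(-Y)\,a_\tau u(-b_i).
\]
So $f_i$ maps $K\cap E(\cU,a_\tau u(-b_i)x)$ into $K\cap E(\cU,x)$. Since $\delta>N-1$, the
differences of the $b_i$ span $M_{m,n}$. By Theorem \ref{tsw}, some product of the
elements $a_\tau u(-b_i)$ moves $x$ into the open set above. Hence
$\dim(K\cap E(\cU,x))\ge\kappa'/(1+\eps_1)$. Now let $\eps_1\to0$.
\end{proof}

\subsection{Diophantine approximation}
Let $x=\Z^{m+n}$, and let $\sys(z)$ be the smallest norm of a nonzero vector of the
lattice $z$. With $H=2^{t/(m+n)}$, the lattice $z_t(Y)$ consists of the vectors
$(H^n(\mathbf p-Y\mathbf q),H^{-m}\mathbf q)$. This gives the correspondence of Dani
\cite{Da}:
\[
\sigma(Y)=\limsup_{t\to\infty}\sys(z_t(Y)),
\]
\[
\liminf_{\mathbf q\to\infty}\|\mathbf q\|^n\min_{\mathbf p}\|Y\mathbf q-\mathbf p\|^m
=\liminf_{t\to\infty}\sys(z_t(Y))^{m+n}.
\]
Moreover $Y$ is badly approximable exactly when its orbit is bounded. So the two sets
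named in Corollary \ref{ccodim} are $E(\cU,x)$ for $\cU=\{\sys<\sigma\}$ and for
$\cU=\{\sys^{m+n}>c\}$.

\begin{proof}[Proof of Theorem \ref{tline}]
By \cite{DS}, every element of $D_\sigma$ is badly approximable. Hence
$D_\sigma=E(\{\sys<\sigma\},\Z^2)$, and Corollary \ref{ccodim} applies with $N=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tcf}]
We use the classical cross-section for continued fractions. For $k\in\mathbb N$ let $C_k$
be the compact set of lattices with a basis
\[
\Big(\frac{\pm1}{\alpha+\beta},\,1\Big),\quad
\Big(\frac{\mp\alpha}{\alpha+\beta},\,\beta\Big),\qquad
k\le\alpha\le k+1,\quad0\le\beta\le1 .
\]
For irrational $Y$, the visits of $z_t(Y)$ to $C_k$ at large times correspond to the
partial quotients equal to $k$. The basis then comes from two consecutive convergents.
Let $\cU$ be the complement of the closure of $\bigcup_{k\notin A}C_k$. Then
$E(\cU,\Z^2)\subset F_A$.

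Conversely, let $Y\in F_A$. Its orbit is bounded, so each limit point $y$ has a bounded
two-sided orbit. Thus $y$ has no nonzero vector on a coordinate axis. The points added
by taking the closure contain $(0,1)$, so $y$ is not one of them. If $y\in C_k$, then
$\alpha$ and $\beta$ are irrational, so $y$ is an interior point of the section. The
orbit of $Y$ then crosses $C_k$ at arbitrarily large times, and so $k\in A$. Hence
$y\in\cU$. Therefore $F_A=E(\cU,\Z^2)$, and Corollary \ref{ccodim} applies.
\end{proof}

\end{document}
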